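\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\title{A P\'olya--Szeg\H{o} principle at fixed principal frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Schwarz symmetrization has a counterpart in which the volume of an open set is replaced by any one of its Poincar\'e--Sobolev constants. As a consequence, among open sets with a prescribed Poincar\'e--Sobolev constant, balls minimize all the constants with a larger exponent. This was known when the prescribed quantity is the torsional rigidity, where it is the {\it Kohler-Jobin inequality}. We deduce that in dimension three the Brezis--Nirenberg threshold is always at least one quarter of the first Dirichlet eigenvalue. We also obtain a sharp Moser--Trudinger inequality on sets of possibly infinite measure, and Makai--type bounds for super-homogeneous exponents.
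\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{11cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}
This paper determines the sharp relation between any two of the {\it generalized principal frequencies}
\[
\lambda_{p,q}(\Omega):=\inf_{\psi\in C^\infty_0(\Omega)}\left\{\int_\Omega|\nabla\psi|^p\,dx\,:\,\int_\Omega|\psi|^q\,dx=1\right\},\qquad 1\le q<p^*,
\]
of a nonempty open set $\Omega\subseteq\mathbb R^N$. Throughout, $N\ge2$ and $1<p<\infty$. We set $p^*=Np/(N-p)$ if $p<N$, and $p^*=\infty$ otherwise.

If $B_R$ is the ball of radius $R$ centered at the origin, then
\[
\lambda_{p,q}(B_R)=R^{-\beta_q}\,\lambda_{p,q}(B_1),\qquad\mbox{where }\ \beta_q:=p-N+\frac{Np}{q}>0.
\]
It is therefore convenient to encode $\lambda_{p,q}(\Omega)$ in the radius of the ball having the same frequency,
\[
R_{p,q}(\Omega):=\left(\frac{\lambda_{p,q}(B_1)}{\lambda_{p,q}(\Omega)}\right)^{\frac1{\beta_q}}\in(0,+\infty].
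\]

\vskip.2cm
\noindent Lower bounds for $\lambda_{p,q}$ in terms of geometry are usually proved for one range of exponents at a time. For instance, let $d_\Omega$ be the distance from $\partial\Omega$. Prinari and Zagati \cite{PZ}, extending a theorem of Makai \cite{Makai} on the torsional rigidity $1/\lambda_{2,1}$, proved that every bounded convex open set satisfies
\begin{equation}\label{eq:makai}
\lambda_{p,q}(\Omega)\ge C_{p,q}\,\|d_\Omega\|^{-p}_{L^{\frac{pq}{p-q}}(\Omega)},\qquad\mbox{for }1\le q\le p,
\end{equation}
with an explicit sharp constant $C_{p,q}$. For $q=p$ the norm is the inradius $r_\Omega$, and \eqref{eq:makai} is the {\it Hersch--Protter inequality}. The method is one-dimensional and stops at $q=p$; see \cite{BM} for what changes beyond this exponent. One is led to ask how much a single frequency says about the others.

The classical answer again concerns torsion. Solving a conjecture of P\'olya and Szeg\H{o} \cite{PS}, Kohler-Jobin \cite{KJ1,KJ2} showed that balls minimize $\lambda_{2,2}$ among sets of given torsional rigidity. Brasco \cite{Bra} extended her technique and obtained
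\begin{equation}\label{eq:KJ}
R_{p,q}(\Omega)\le R_{p,1}(\Omega),\qquad\mbox{for every }1<q<p^*.
\end{equation}
Optimal inequalities in the opposite direction, or between different values of $p$, have recently been proved for convex sets \cite{DP,Deng}. However, to our knowledge, no analogue of \eqref{eq:KJ} has been proved with the exponent $1$ replaced by a larger one, not even when the reference quantity is the first eigenvalue of the Laplacian.

\subsection{Rearrangement at fixed frequency: the main result}
We denote by $\mathcal D^{1,p}_0(\Omega)$ the completion of $C^\infty_0(\Omega)$ for the norm $\|\nabla u\|_{L^p(\Omega)}$. It embeds in $L^m(\Omega)$ whenever $\lambda_{p,m}(\Omega)>0$.

\begin{thm}[P\'olya--Szeg\H{o} principle at fixed frequency]\label{thm:main}
Let $1\le m<p^*$ and let $\Omega\subseteq\mathbb R^N$ be an open set with $\lambda_{p,m}(\Omega)>0$. Let $B$ be the ball centered at the origin such that
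\[
\lambda_{p,m}(B)=\lambda_{p,m}(\Omega).
\]
Then, for every $u\in\mathcal D^{1,p}_0(\Omega)$, there exists a non-negative, radially non-increasing function $u^\sharp\in W^{1,p}_0(B)$ such that
\begin{equation}\label{eq:main1}
\int_B|\nabla u^\sharp|^p\,dx\le\int_\Omega|\nabla u|^p\,dx
\end{equation}
and
\begin{equation}\label{eq:main2}
\int_B\Phi\big((u^\sharp)^m\big)\,dx\ge\int_\Omega\Phi\big(|u|^m\big)\,dx,
\end{equation}
for every convex non-decreasing function $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$.
\end{thm}

The same function $u^\sharp$ works for all $\Phi$. No growth condition is imposed on $\Phi$, and $\Omega$ may have infinite measure. The choice $\Phi(t)=t$ shows that $B$ cannot be replaced by a smaller ball. When $m=1$, the theorem is essentially the rearrangement of \cite{KJ2,Bra}.

Taking for $\Phi$ a power, we find that the radii $R_{p,q}(\Omega)$ are ordered.

\begin{cor}[Kohler-Jobin inequality for every pair of exponents]\label{cor:KJ}
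Let $1\le m<q<p^*$. Then every open set $\Omega\subseteq\mathbb R^N$ satisfies $R_{p,q}(\Omega)\le R_{p,m}(\Omega)$, that is
\begin{equation}\label{eq:KJnew}
\frac{\lambda_{p,q}(\Omega)}{\lambda_{p,q}(B_1)}\ge\left(\frac{\lambda_{p,m}(\Omega)}{\lambda_{p,m}(B_1)}\right)^{\frac{\beta_q}{\beta_m}}.
\end{equation}
If $\Omega$ is bounded and connected, equality holds if and only if $\Omega$ is a ball, up to a set of zero $p$-capacity.
\end{cor}

The proof of Theorem \ref{thm:main} starts as in \cite{PS,KJ2,Bra}, by considering test functions with the same level sets as $u$. This produces a one-dimensional problem with a weight $\sigma$, on which the isoperimetric inequality imposes a pointwise bound. For $m=1$ the one-dimensional frequency is given by a functional which is linear in $\sigma$ (the {\it modified torsional rigidity}), and $u^\sharp$ can be written down. For $m>1$ there is no such formula, and for $m>p$ the one-dimensional extremals need not even be unique.

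We obtain $u^\sharp$ instead by optimizing the weight and the function together. The key tool is Lemma \ref{lem:swap}, an exchange argument which shows that the optimal function decreases faster than {\it every} extremal of the one-dimensional frequency. This forces the optimal weight to be that of a ball.

\subsection{Critical exponents and convex sets}
Since $\Phi$ is arbitrary, Theorem \ref{thm:main} also applies to problems with critical growth. Let $S=3(\pi/2)^{4/3}$ be the Sobolev constant of $\mathbb R^3$. The {\it Brezis--Nirenberg threshold} $\lambda^*(\Omega)$ of an open set $\Omega\subseteq\mathbb R^3$ is the largest $\lambda$ such that
\[
\int_\Omega|\nabla u|^2\,dx\ge\lambda\int_\Omega u^2\,dx+S\left(\int_\Omega u^6\,dx\right)^{\frac13},\qquad\mbox{for every }u\in C^\infty_0(\Omega).
\]
Brezis and Nirenberg \cite{BN} proved that
\begin{equation}\label{eq:BNball}
\lambda^*(B)=\frac14\,\lambda_{2,2}(B),\qquad\mbox{for every ball }B\subset\mathbb R^3,
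\end{equation}
and that balls minimize $\lambda^*$ at given volume. Druet \cite{Dr} characterized $\lambda^*$ through the regular part of a Green function. It is an old conjecture that balls also minimize the ratio $\lambda^*/\lambda_{2,2}$, see \cite{BF}. We confirm it for all open sets.

\begin{cor}[Brezis--Nirenberg threshold]\label{cor:BN}
For every open set $\Omega\subseteq\mathbb R^3$ and every $u\in C^\infty_0(\Omega)$, it holds
\begin{equation}\label{eq:BN}
\int_\Omega|\nabla u|^2\,dx\ge\frac{\lambda_{2,2}(\Omega)}4\int_\Omega u^2\,dx+S\left(\int_\Omega u^6\,dx\right)^{\frac13}.
\end{equation}
Both constants $1/4$ and $S$ are sharp.
\end{cor}

For $p=N$, let $\alpha_N=N\,(N|B_1|)^{1/(N-1)}$ and consider the {\it Moser--Trudinger constant}
\[
\mathcal M(\Omega):=\sup_{u\in C^\infty_0(\Omega)}\left\{\int_\Omega\sum_{j\ge N-1}\frac{\alpha_N^j}{j!}\,|u|^{\frac{jN}{N-1}}\,dx\,:\,\int_\Omega|\nabla u|^N\,dx\le1\right\}.
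\]
In the plane the integrand is $e^{4\pi u^2}-1$. This constant is finite on bounded sets \cite{Mo}, and in general it is finite exactly when $\lambda_{N,N}(\Omega)>0$, see \cite{MS,BaM}. The next result is the sharp quantitative form of this fact.

\begin{cor}[Moser--Trudinger inequality]\label{cor:MT}
For every open set $\Omega\subseteq\mathbb R^N$ with $\lambda_{N,N}(\Omega)>0$, it holds
\[
\mathcal M(\Omega)\,\lambda_{N,N}(\Omega)\le\mathcal M(B_1)\,\lambda_{N,N}(B_1).
\]
\end{cor}

Finally, by \eqref{eq:KJnew} any lower bound for one frequency passes to all the larger exponents. In the case of \eqref{eq:makai}, this gives the following estimates, which include the range $q>p$.

\begin{cor}[Makai--type inequality]\label{cor:makai}
Let $\Omega\subset\mathbb R^N$ be a bounded convex open set, let $1\le m\le p$ and $m\le q<p^*$. Then
\begin{equation}\label{eq:makainew}
\lambda_{p,q}(\Omega)\ge\lambda_{p,q}(B_1)\left(\frac{C_{p,m}}{\lambda_{p,m}(B_1)}\,\|d_\Omega\|^{-p}_{L^{\frac{pm}{p-m}}(\Omega)}\right)^{\frac{\beta_q}{\beta_m}}.
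\end{equation}
In particular, with a constant independent of $q$,
\[
r_\Omega\le R_{p,q}(\Omega)\le\left(\frac{\lambda_{p,p}(B_1)}{C_{p,p}}\right)^{\frac1p}r_\Omega,\qquad\mbox{for every }p\le q<p^*.
\]
\end{cor}

Unlike the previous results, \eqref{eq:makainew} is not claimed to be sharp when $q>m$. We do not determine the best constant in the Hersch--Protter inequality for $q>p$.

\subsection{Plan of the paper}
Section \ref{sec:prel} introduces the one-dimensional problems and relates them to $\Omega$ and to balls. Section \ref{sec:main} contains the exchange lemma and the proof of Theorem \ref{thm:main}. In Section \ref{sec:KJ} we prove Corollaries \ref{cor:KJ} and \ref{cor:makai}. The critical inequalities are proved in Section \ref{sec:critical}.

\section{Preliminaries}\label{sec:prel}

\noindent We fix $1\le m<p^*$ and $L>0$, and we write $p'$ and $m'$ for the conjugate exponents. Unless otherwise specified, integrals and norms of functions of one variable are taken on $(0,L)$.

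We set
\[
I(s):=N\,|B_1|^{\frac1N}s^{1-\frac1N},\qquad\rho(s):=I(s)^{-p'},\qquad M(s):=\left(\int_s^L\rho\right)^{\frac1{p'}}.
\]
Thus $I(s)$ is the perimeter of a ball of measure $s$. Since $1/m>1/p-1/N$, we have
\begin{equation}\label{eq:integr}
s^{\frac{p'}m}\rho(s)\in L^1(0,L)\qquad\mbox{and}\qquad M\in L^m(0,L).
\end{equation}

Let $\mathcal S$ be the set of measurable {\it weights} $\sigma$ on $(0,L)$ with $0\le\sigma\le\rho$. For $\sigma\in\mathcal S$, we denote by $X_\sigma$ the convex cone of the functions
\begin{equation}\label{eq:X}
v(s)=\int_s^L\xi\,\sigma,\qquad\mbox{with }\xi\ge0\mbox{ Borel and }\ E_\sigma(v):=\int_0^L\xi^p\,\sigma<\infty.
\end{equation}
Equivalently, $v$ is non-increasing and locally absolutely continuous on $(0,L]$, it satisfies $v(L)=0$ and $v'=0$ a.\,e. on $\{\sigma=0\}$, and
\[
E_\sigma(v)=\int_{\{\sigma>0\}}|v'|^p\,\sigma^{1-p}<\infty.
\]
By H\"older's inequality,
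\begin{equation}\label{eq:dom}
0\le v\le E_\sigma(v)^{\frac1p}\,M,\qquad\mbox{for every }v\in X_\sigma.
\end{equation}
If $\sigma\not\equiv0$, we let $b(\sigma)\in(0,L]$ be the smallest number $b$ such that $\sigma=0$ a.\,e. on $(b,L)$.

\vskip.2cm
For a non-negative $f\in L^{m'}(0,L)$, the corresponding capital letter will always denote the primitive
\[
F(s):=\int_0^sf\le\|f\|_{m'}\,s^{\frac1m}.
\]
By Fubini's theorem and H\"older's inequality, every $v$ as in \eqref{eq:X} with $E_\sigma(v)\le1$ satisfies
\begin{equation}\label{eq:dual}
\int_0^Lf\,v=\int_0^LF\,\xi\,\sigma\le\left(\int_0^LF^{p'}\sigma\right)^{\frac1{p'}}.
\end{equation}
The right-hand side is finite by \eqref{eq:integr}. When it is positive, equality holds if and only if $v$ is the function
\begin{equation}\label{eq:vf}
v_{f,\sigma}(s):=\left(\int_0^LF^{p'}\sigma\right)^{-\frac1p}\int_s^LF^{p'-1}\sigma,
\end{equation}
for which $E_\sigma(v_{f,\sigma})=1$.

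We define
\[
D(\sigma):=\sup_{g\in\mathcal G}\int_0^LG^{p'}\sigma,\qquad\mbox{where }\ \mathcal G:=\big\{g\ge0\,:\,\|g\|_{m'}\le1\big\}.
\]
By \eqref{eq:dual} and its equality case,
\begin{equation}\label{eq:D}
D(\sigma)^{p-1}=\sup\big\{\|v\|_m^p\,:\,v\in X_\sigma,\ E_\sigma(v)\le1\big\}.
\end{equation}
Hence $D(\sigma)^{1-p}$ is the one-dimensional counterpart of $\lambda_{p,m}$.

\begin{lemma}\label{lem:compact}
The following facts hold:
\begin{enumerate}
\item every sequence $\{g_n\}\subset\mathcal G$ has a subsequence such that $G_n^{p'}\rho\to G^{p'}\rho$ in $L^1(0,L)$, for some $g\in\mathcal G$. In particular, the supremum $D(\sigma)$ is attained;
\vskip.1cm
\item let $\sigma_n\in\mathcal S$ and $v_n\in X_{\sigma_n}$, with $E_{\sigma_n}(v_n)\le1$. Then there exist $\sigma\in\mathcal S$ and $v\in X_\sigma$ such that, along a subsequence,
\[
v_n\to v\ \mbox{ in }L^m(0,L),\qquad E_\sigma(v)\le1,\qquad D(\sigma)\le\liminf_{n\to\infty}D(\sigma_n);
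\]
\item let $\sigma\not\equiv0$, let $g\in\mathcal G$ attain $D(\sigma)$ and set $w=v_{g,\sigma}$. Then $w$ attains the supremum in \eqref{eq:D} and it is positive on $(0,b(\sigma))$. Moreover,
\[
g=\left(\frac w{\|w\|_m}\right)^{m-1}\qquad\mbox{a.\,e. on }(0,b(\sigma)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a weak$^*$ limit $g$ in $L^{m'}$. Then $G_n\to G$ pointwise and $G_n\le s^{1/m}$. By \eqref{eq:integr}, the Dominated Convergence Theorem applies.

\vskip.1cm
(2) We may assume that $\sigma_n/\rho\to\sigma/\rho$ weakly$^*$ in $L^\infty$, with $\sigma\in\mathcal S$. Since
\[
\int_0^L|v_n'|^p\rho^{1-p}\le E_{\sigma_n}(v_n)\le1,
\]
we may also assume that $v_n\to v$ uniformly and weakly in $W^{1,p}(\delta,L)$, for every $\delta>0$. By \eqref{eq:integr} and \eqref{eq:dom}, the convergence holds in $L^m$ as well.

Let $\zeta\ge0$ be bounded and vanish near $0$. Young's inequality gives
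\[
\int_0^L\big(-p\,\zeta\,v_n'-(p-1)\,\zeta^{p'}\sigma_n\big)\le E_{\sigma_n}(v_n)\le1.
\]
We pass to the limit and then take the supremum over $\zeta$. This yields $v'=0$ a.\,e. on $\{\sigma=0\}$ and $E_\sigma(v)\le1$. Finally, for each $g\in\mathcal G$ we have $G^{p'}\rho\in L^1$, so that $\int G^{p'}\sigma_n\to\int G^{p'}\sigma$. The inequality for $D$ follows.

\vskip.1cm
(3) We have
\[
0<D(\sigma)^{\frac1{p'}}=\int_0^Lg\,w\le\|w\|_m\le D(\sigma)^{\frac1{p'}}.
\]
Thus $w$ is extremal. The equality case in H\"older's inequality gives the formula for $g$ a.\,e. on $\{w>0\}$. This set contains a right neighborhood of $0$, hence $G>0$ on $(0,L]$. By \eqref{eq:vf}, it follows that $w>0$ on $(0,b(\sigma))$.
\end{proof}

Balls correspond to the weights which are as large as possible on an initial interval and vanish afterwards.

\begin{lemma}\label{lem:ball}
Let $0<b\le L$, let $\sigma=\rho\,1_{(0,b)}$ and let $B^b$ be the ball of measure $b$ centered at the origin. The formula $V(x)=v(|B_1|\,|x|^N)$ defines a bijection between $X_\sigma$ and the non-negative, radially non-increasing functions of $W^{1,p}_0(B^b)$. The functions $v$ and $V$ are equimeasurable, and
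\[
\int_{B^b}|\nabla V|^p\,dx=E_\sigma(v),\qquad D(\sigma)^{p-1}=\frac1{\lambda_{p,m}(B^b)}.
\]
\end{lemma}

\begin{proof}
With $s=|B_1||x|^N$ we have $|\nabla V(x)|=I(s)\,|v'(s)|$, and $I^p=\rho^{1-p}$. This gives the identity between the energies. The membership of $V$ in $W^{1,p}_0(B^b)$ follows by approximation with $\min\{V,v(\delta)\}$, as $\delta\to0$. The last formula is a consequence of \eqref{eq:D} and of the classical P\'olya--Szeg\H{o} principle.
\end{proof}

The next lemma is the method of prescribed level sets of \cite{PS}, in the form we need. We denote by $u^*$ the non-increasing rearrangement of $|u|$ on $(0,L)$.

\begin{lemma}\label{lem:levels}
Let $\lambda_{p,m}(\Omega)>0$, let $u\in C^\infty_0(\Omega)\setminus\{0\}$ and let $L>|\{u\ne0\}|$. Then there exists $\sigma\in\mathcal S$ such that
\[
u^*\in X_\sigma,\qquad E_\sigma(u^*)=\int_\Omega|\nabla u|^p\,dx,\qquad D(\sigma)^{p-1}\le\frac1{\lambda_{p,m}(\Omega)}.
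\]
\end{lemma}

\begin{proof}
Let $t_0=\max|u|$ and $\mu(t)=|\{|u|>t\}|$. As $u$ is continuous, $\mu$ is strictly decreasing on $[0,t_0]$. Hence
\begin{equation}\label{eq:inverse}
u^*(\mu(t))=t,\qquad\mbox{and}\qquad\mu(t)>s\iff t<u^*(s).
\end{equation}
By Sard's theorem, almost every $t\in(0,t_0)$ is a regular value of $|u|$. For these values we set
\[
P(t):=\int_{\{|u|=t\}}|\nabla u|^{p-1}\,d\mathcal H^{N-1}\in(0,\infty),
\]
while we set $P(t)=1$ for the remaining ones. The isoperimetric inequality, H\"older's inequality and the coarea formula give, for a.\,e. $t$,
\[
I(\mu(t))\le P(t)^{\frac1p}\left(\int_{\{|u|=t\}}\frac{d\mathcal H^{N-1}}{|\nabla u|}\right)^{\frac1{p'}}\le P(t)^{\frac1p}\,|\mu'(t)|^{\frac1{p'}}.
\]
In other words, $P^{1-p'}\le\rho(\mu)\,|\mu'|$. Since $\mu$ is monotone, the image under $\mu$ of the measure $|\mu'|\,dt$ is bounded by the Lebesgue measure. Therefore the image of $P^{1-p'}dt$ has a density $\sigma\in\mathcal S$, that is
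\begin{equation}\label{eq:push}
\int_0^{t_0}\psi(\mu(t))\,P(t)^{1-p'}\,dt=\int_0^L\psi\,\sigma,\qquad\mbox{for every Borel function }\psi\ge0.
\end{equation}

Given a Borel function $\xi\ge0$, let
\[
\varphi(t):=\int_0^t\xi(\mu(\tau))\,P(\tau)^{1-p'}\,d\tau.
\]
We use \eqref{eq:push} with $\psi=\xi\,1_{(s,L)}$ and with $\psi=\xi^p$. Taking \eqref{eq:inverse} into account, we get
\begin{equation}\label{eq:transfer}
\int_s^L\xi\,\sigma=\varphi(u^*(s))\qquad\mbox{and}\qquad\int_0^L\xi^p\sigma=\int_0^{t_0}(\varphi')^p\,P\,dt.
\end{equation}
The choice $\xi=P(u^*)^{p'-1}$ gives $\varphi(t)=t$. By the coarea formula, this proves the first two assertions.

Now let $v\in X_\sigma$ be arbitrary, with $\xi$ as in \eqref{eq:X}, and let $\varphi_k(t)=\int_0^t\min\{\varphi',k\}$. The function $\varphi_k(|u|)$ is Lipschitz and has compact support in $\Omega$. Hence, by the coarea formula and \eqref{eq:transfer},
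\[
\lambda_{p,m}(\Omega)\,\|\varphi_k(u^*)\|_m^p\le\int_\Omega|\nabla\varphi_k(|u|)|^p\,dx=\int_0^{t_0}(\varphi_k')^p\,P\,dt\le E_\sigma(v).
\]
As $k\to\infty$, the functions $\varphi_k(u^*)$ increase to $v$. We conclude by \eqref{eq:D}.
\end{proof}

\section{Proof of the main result}\label{sec:main}

\noindent We begin with the exchange lemma. It says that a function which does not decrease faster than an extremal can be made more concentrated at no cost in energy.

\begin{lemma}\label{lem:swap}
Let $\sigma\in\mathcal S$, $\sigma\not\equiv0$, and set $b=b(\sigma)$. Let $v,w\in X_\sigma$ be positive on $(0,b)$, and assume that $w$ attains the supremum in \eqref{eq:D}. If $v/w$ is not non-increasing on $(0,b)$, then there exists $\widetilde v\in X_\sigma$ such that
\[
E_\sigma(\widetilde v)\le E_\sigma(v)\qquad\mbox{and}\qquad\int_0^L\Psi(\widetilde v^{\,m})\ge\int_0^L\Psi(v^m),
\]
for every convex Lipschitz function $\Psi$ on $[0,\infty)$. The last inequality is strict if $\Psi$ is strictly convex.
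\end{lemma}

\begin{proof}
The function $k=v/w$ is continuous and positive on $(0,b)$. For $a\in(0,b)$, we define
\[
A_-(a):=\int_0^a\big(k(a)^m-k^m\big)_+\,w^m,\qquad A_+(a):=\int_a^b\big(k^m-k(a)^m\big)_+\,w^m.
\]
These are finite and continuous functions of $a$, because $v,w\in L^m$. We claim that
\begin{equation}\label{eq:balance}
A_-(a)=A_+(a)>0,\qquad\mbox{for some }a\in(0,b).
\end{equation}

By assumption, there exists $a_0\in(0,b)$ such that $\inf_{(0,a_0)}k<k(a_0)$. Take a sequence in $(0,a_0)$ along which $k$ tends to this infimum. Along it, $A_-$ tends to $0$. On the other hand $A_+$ stays away from $0$, thanks to the contribution of a right neighborhood of $a_0$. Thus we can choose $a_1<a_0$ with
\[
k(a_1)<k(a_0)\qquad\mbox{and}\qquad A_-(a_1)<A_+(a_1).
\]
Next, take a sequence in $(a_1,b)$ along which $k$ tends to $\sup_{(a_1,b)}k\in(k(a_1),+\infty]$. Along it, $A_+$ tends to $0$ by dominated convergence. On the other hand $A_-$ stays away from $0$, thanks to the contribution of a left neighborhood of $a_1$. Thus we can choose $a_2>a_1$ with
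\[
k(a_1)<k(a_2)\qquad\mbox{and}\qquad A_-(a_2)>A_+(a_2).
\]
By continuity, $A_-(a)=A_+(a)$ for some $a\in(a_1,a_2)$. If the common value were $0$, we would have $k(a_1)\ge k(a)\ge k(a_2)$, which is false. This proves \eqref{eq:balance}.

\vskip.1cm
We fix $a$ as in \eqref{eq:balance} and set $c=k(a)$, so that $v(a)=c\,w(a)$. We define
\[
\widetilde v:=\begin{cases}\max\{v,c\,w\},&\mbox{on }(0,a],\\ \min\{v,c\,w\},&\mbox{on }[a,L],\end{cases}
\qquad\qquad
\widetilde w:=\begin{cases}\min\{v,c\,w\},&\mbox{on }(0,a],\\ \max\{v,c\,w\},&\mbox{on }[a,L].\end{cases}
\]
Both functions belong to $X_\sigma$, and
\[
E_\sigma(\widetilde v)+E_\sigma(\widetilde w)=E_\sigma(v)+E_\sigma(c\,w).
\]
Moreover,
\begin{equation}\label{eq:samenorm}
\int_0^L\big(\widetilde v^{\,m}-v^m\big)=\int_0^L\big((c\,w)^m-\widetilde w^{\,m}\big)=A_-(a)-A_+(a)=0.
\end{equation}
Since $w$ is extremal and $\|\widetilde w\|_m=\|c\,w\|_m$, we have $E_\sigma(\widetilde w)\ge E_\sigma(c\,w)$. Consequently $E_\sigma(\widetilde v)\le E_\sigma(v)$.

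Finally, $\widetilde v\ge v\ge v(a)$ on $(0,a)$, while $\widetilde v\le v\le v(a)$ on $(a,L)$. Hence, if $\gamma$ is a subgradient of $\Psi$ at $v(a)^m$, then
\[
\Psi(\widetilde v^{\,m})-\Psi(v^m)\ge\gamma\,\big(\widetilde v^{\,m}-v^m\big),\qquad\mbox{on }(0,L).
\]
If $\Psi$ is strictly convex, this inequality is strict wherever $\widetilde v\ne v$. That set has positive measure, by \eqref{eq:balance}. Integrating and using \eqref{eq:samenorm}, we conclude.
\end{proof}

\vskip.2cm
\noindent{\it Proof of Theorem \ref{thm:main}.} In the first four parts, we assume that $u\in C^\infty_0(\Omega)$ and $\int_\Omega|\nabla u|^p\,dx=1$. We fix $L>|\{u\ne0\}|$ and we set
\[
D_0:=\lambda_{p,m}(\Omega)^{-\frac1{p-1}},\qquad T:=\max|u|^m.
\]

\vskip.2cm
\noindent{\it Part 1: an auxiliary maximization problem.}
For a non-negative $v\in L^m(0,L)$, we define
\[
h_v(t):=\int_0^L(v^m-t)_+,\qquad\mbox{for }t\ge0.
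\]
We are looking for a function on $B$ whose profile $v$ satisfies $h_v\ge h_{u^*}$.

Let $\Phi_0(y)=y+e^{-y}-1$. This function is increasing, Lipschitz and strictly convex on $[0,\infty)$, and $0\le\Phi_0(y)\le y$. For $\varepsilon>0$, we set
\[
J(v):=\varepsilon\int_0^L\Phi_0(v^m)-\frac12\int_0^T\big(h_{u^*}(t)-h_v(t)\big)_+^2\,dt.
\]
We maximize $J(v)$ over the class
\[
\mathcal A:=\Big\{(\sigma,v)\,:\,\sigma\in\mathcal S,\ D(\sigma)\le D_0,\ v\in X_\sigma,\ E_\sigma(v)\le1\Big\}.
\]
By Lemma \ref{lem:levels}, this class contains a pair whose second element is $u^*$. Since $J$ is continuous in $L^m$, Part (2) of Lemma \ref{lem:compact} provides a maximizer $(\sigma,v)$, which we now fix. We have
\begin{equation}\label{eq:Jpos}
J(v)\ge J(u^*)>0.
\end{equation}
In particular $v\not\equiv0$ and $\sigma\not\equiv0$. We write $b=b(\sigma)$.

\vskip.2cm
\noindent{\it Part 2: optimality with respect to the function.}
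We set
\[
\Phi_1(y):=\varepsilon\,\Phi_0(y)+\int_0^T\big(h_{u^*}(t)-h_v(t)\big)_+\,(y-t)_+\,dt,\qquad f:=m\,\Phi_1'(v^m)\,v^{m-1}.
\]
The derivative $\Phi_1'$ is continuous, bounded and strictly increasing, and $\Phi_1'(0)=0$. Hence $f\in L^{m'}$, and $f>0$ wherever $v>0$. In particular $F>0$ on $(0,L]$.

Let $\widetilde v\in L^m$ be non-negative. We apply the elementary inequality
\[
-\frac12\,(x-\delta)_+^2\ge-\frac12\,x_+^2+x_+\,\delta-\frac12\,\delta^2
\]
with $x=h_{u^*}(t)-h_v(t)$ and $\delta=h_{\widetilde v}(t)-h_v(t)$. Observe that $|\delta|\le\|\widetilde v^{\,m}-v^m\|_1$. Since $y\mapsto\Phi_1(y^m)$ is convex, we obtain
\begin{equation}\label{eq:linear}
\begin{split}
J(\widetilde v)-J(v)&\ge\int_0^L\big(\Phi_1(\widetilde v^{\,m})-\Phi_1(v^m)\big)-\frac T2\,\|\widetilde v^{\,m}-v^m\|_1^2\\
&\ge\int_0^Lf\,(\widetilde v-v)-\frac T2\,\|\widetilde v^{\,m}-v^m\|_1^2.
\end{split}
\end{equation}
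The last term is $O(\|\widetilde v-v\|_m^2)$, as $\widetilde v\to v$ in $L^m$.

We choose $\widetilde v=v+\tau\,(v_{f,\sigma}-v)$, so that $(\sigma,\widetilde v)\in\mathcal A$ for $0<\tau<1$. Letting $\tau\to0$, we get $\int f\,v\ge\int f\,v_{f,\sigma}$. By the equality case in \eqref{eq:dual}, this means that
\begin{equation}\label{eq:EL}
v=v_{f,\sigma}.
\end{equation}
In particular $v>0$ on $(0,b)$. Moreover, $v$ is non-constant on every interval where $\sigma\not\equiv0$.

\vskip.2cm
\noindent{\it Part 3: comparison with the extremals.}
Let $g\in\mathcal G$ be {\it any} maximizer for $D(\sigma)$. We claim that $F/G$ is non-increasing on $(0,b)$ and that
\begin{equation}\label{eq:order}
\frac{F(s_1)}{G(s_1)}>\frac{F(s_2)}{G(s_2)},\qquad\mbox{if }0<s_1<s_2<b\ \mbox{ and }\ \sigma\not\equiv0\mbox{ on }(0,s_2).
\end{equation}

Indeed, let $w=v_{g,\sigma}$, as in Part (3) of Lemma \ref{lem:compact}. Then $v/w$ is non-increasing on $(0,b)$. Otherwise, Lemma \ref{lem:swap} would give $\widetilde v$ such that
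\[
(\sigma,\widetilde v)\in\mathcal A,\qquad h_{\widetilde v}\ge h_v,\qquad\int_0^L\Phi_0(\widetilde v^{\,m})>\int_0^L\Phi_0(v^m),
\]
and thus $J(\widetilde v)>J(v)$.

Now, a.\,e. on $(0,b)$ we have
\[
\frac fg=m\,\|w\|_m^{m-1}\ \Phi_1'(v^m)\,\left(\frac vw\right)^{m-1}.
\]
The right-hand side is a product of positive, continuous, non-increasing functions. If $\sigma\not\equiv0$ on $(0,s_2)$, the factor $\Phi_1'(v^m)$ is non-constant on this interval, and so is the product. Since $F(s)/G(s)$ is the average of $f/g$ on $(0,s)$ with respect to the positive weight $g$, the claim follows.

\vskip.2cm
\noindent{\it Part 4: optimality with respect to the weight.}
We now show that
\begin{equation}\label{eq:bang}
\sigma=\rho\,1_{(0,b)}.
\end{equation}
We argue by contradiction. If \eqref{eq:bang} fails, there exists $s_1<b$ such that $\sigma<\rho$ on a subset of $(0,s_1)$ of positive measure. By the definition of $b$, we can choose $s_2\in(s_1,b)$ with $\sigma\not\equiv0$ on $(0,s_2)$. The functions
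\[
\eta_1:=\min\{\rho-\sigma,1\}\,1_{(0,s_1)},\qquad\eta_2:=\sigma\,1_{(s_2,b)}
\]
are bounded, non-negative and not identically zero. We set
\[
\alpha:=\frac{\displaystyle\int_0^LF^{p'}\eta_1}{\displaystyle\int_0^LF^{p'}\eta_2}>0.
\]

Let $g$ be any maximizer for $D(\sigma)$, and let $\gamma_i=G(s_i)/F(s_i)$. By Part 3, we have $\gamma_1<\gamma_2$, $G\le\gamma_1F$ on $(0,s_1)$ and $G\ge\gamma_2F$ on $(s_2,b)$. Therefore
\begin{equation}\label{eq:strict}
\int_0^LG^{p'}\eta_1\le\left(\frac{\gamma_1}{\gamma_2}\right)^{p'}\alpha\int_0^LG^{p'}\eta_2<\alpha\int_0^LG^{p'}\eta_2.
\end{equation}

On the other hand, fix $0<\kappa<\alpha$. For small $\tau>0$, the weight
\[
\sigma_{\kappa,\tau}:=\sigma+\tau\,(\eta_1-\kappa\,\eta_2)
\]
belongs to $\mathcal S$. Let $v_\tau=v_{f,\sigma_{\kappa,\tau}}$. By \eqref{eq:vf} and \eqref{eq:EL}, we have $\|v_\tau-v\|_m=O(\tau)$. Moreover,
\[
\int_0^Lf\,v_\tau=\left(\int_0^LF^{p'}\sigma+\tau\,(\alpha-\kappa)\int_0^LF^{p'}\eta_2\right)^{\frac1{p'}}=\int_0^Lf\,v+c\,\tau+o(\tau),
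\]
for some $c>0$. By \eqref{eq:linear}, it follows that $J(v_\tau)>J(v)$ for small $\tau$. Hence the pair $(\sigma_{\kappa,\tau},v_\tau)$ is not in $\mathcal A$. Since $E_{\sigma_{\kappa,\tau}}(v_\tau)=1$, the only possibility is that $D(\sigma_{\kappa,\tau})>D_0$.

We can thus choose $\kappa_n\nearrow\alpha$, $\tau_n\searrow0$ and $g_n\in\mathcal G$ such that
\[
\int_0^LG_n^{p'}\sigma+\tau_n\int_0^LG_n^{p'}(\eta_1-\kappa_n\,\eta_2)>D_0\ge D(\sigma)\ge\int_0^LG_n^{p'}\sigma.
\]
In particular, $\int G_n^{p'}(\eta_1-\kappa_n\eta_2)>0$. We pass to the limit by Part (1) of Lemma \ref{lem:compact}, recalling that $\sigma,\eta_1,\eta_2\le\rho$. We find $g\in\mathcal G$ with
\[
\int_0^LG^{p'}\sigma\ge D(\sigma)\qquad\mbox{and}\qquad\int_0^LG^{p'}\eta_1\ge\alpha\int_0^LG^{p'}\eta_2.
\]
So $g$ is a maximizer for $D(\sigma)$ which violates \eqref{eq:strict}. This contradiction proves \eqref{eq:bang}.

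\vskip.2cm
\noindent{\it Part 5: conclusion.}
By \eqref{eq:bang} and Lemma \ref{lem:ball}, the constraint $D(\sigma)\le D_0$ reads $\lambda_{p,m}(B^b)\ge\lambda_{p,m}(B)$. Hence $B^b\subseteq B$. Thus $v$ is the profile of a non-negative, radially non-increasing function $V_\varepsilon\in W^{1,p}_0(B)$ with $\int_B|\nabla V_\varepsilon|^p\,dx\le1$. By \eqref{eq:Jpos} and \eqref{eq:D},
\[
\frac12\int_0^T\left(h_{u^*}(t)-\int_B(V_\varepsilon^m-t)_+\,dx\right)_+^2dt\le\varepsilon\,\|v\|_m^m\le\varepsilon\,\lambda_{p,m}(\Omega)^{-\frac mp}.
\]
Along a sequence $\varepsilon\to0$, the functions $V_\varepsilon$ converge to some $u^\sharp$, weakly in $W^{1,p}_0(B)$ and strongly in $L^m(B)$. The limit is non-negative and radially non-increasing, and it satisfies \eqref{eq:main1}. Moreover,
\begin{equation}\label{eq:major}
\int_B\big((u^\sharp)^m-t\big)_+\,dx\ge\int_\Omega\big(|u|^m-t\big)_+\,dx,\qquad\mbox{for every }t\ge0.
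\end{equation}
Indeed, this holds for a.\,e. $t\in[0,T]$, both sides are continuous in $t$, and the right-hand side vanishes for $t\ge T$.

By homogeneity, \eqref{eq:main1} and \eqref{eq:major} can be achieved for every $u\in C^\infty_0(\Omega)$. For $u\in\mathcal D^{1,p}_0(\Omega)$, we take $u_n\in C^\infty_0(\Omega)$ converging to $u$, hence converging in $L^m(\Omega)$ as well. We let $u^\sharp$ be a weak limit of the functions $u_n^\sharp$ in $W^{1,p}_0(B)$. Both \eqref{eq:main1} and \eqref{eq:major} pass to the limit, by the same compactness argument.

Finally, every $\Phi$ as in the statement can be written as
\begin{equation}\label{eq:repr}
\Phi(y)=\int_{[0,\infty)}(y-t)_+\,d\nu(t),
\end{equation}
for a non-negative measure $\nu$. Integrating \eqref{eq:major} with respect to $\nu$, we get \eqref{eq:main2}.
\qed

\section{Comparison between principal frequencies}\label{sec:KJ}

\noindent{\it Proof of Corollary \ref{cor:KJ}.} We may assume that $\lambda_{p,m}(\Omega)>0$. Let $B$ be as in Theorem \ref{thm:main}. For $u\in\mathcal D^{1,p}_0(\Omega)$, we use \eqref{eq:main2} with $\Phi(y)=y^{q/m}$ and obtain
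\begin{equation}\label{eq:chain}
\int_\Omega|\nabla u|^p\,dx\ge\int_B|\nabla u^\sharp|^p\,dx\ge\lambda_{p,q}(B)\,\|u^\sharp\|_{L^q(B)}^p\ge\lambda_{p,q}(B)\,\|u\|_{L^q(\Omega)}^p.
\end{equation}
Hence $\lambda_{p,q}(\Omega)\ge\lambda_{p,q}(B)$, which is \eqref{eq:KJnew}.

Now let $\Omega$ be bounded and connected, and assume that equality holds. Let $u\ge0$ be an extremal for $\lambda_{p,q}(\Omega)$. By the strong minimum principle, it is positive in $\Omega$. For this function, all the inequalities in \eqref{eq:chain} are equalities.

The measure $\nu$ associated with $\Phi(y)=y^{q/m}$ in \eqref{eq:repr} has a positive density on $(0,\infty)$. Thus equality holds in \eqref{eq:major} for every $t$. Differentiating in $t$, we see that $u$ and $u^\sharp$ are equimeasurable. In other words, $u^\sharp$ is the Schwarz symmetrization of $u$, and the two functions have the same energy.

Moreover, $u^\sharp(x)=U(|x|)$ is an extremal for $\lambda_{p,q}(B)$. Its Euler--Lagrange equation gives, for some $c>0$,
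\[
r^{N-1}\,|U'(r)|^{p-1}=c\int_0^rt^{N-1}\,U(t)^{q-1}\,dt>0,\qquad\mbox{for }0<r<R_{p,m}(\Omega).
\]
So $u^\sharp$ is positive in $B$, and its gradient vanishes there only at the center.

By the theorem of Brothers and Ziemer \cite{BZ}, equality in the classical P\'olya--Szeg\H{o} inequality forces $u$ to be a translate of its symmetrization, provided the gradient of the latter is non-zero a.\,e. on its support. Hence, after a translation, $u=u^\sharp$ a.\,e. in $\mathbb R^N$. As $u>0$ in $\Omega$, we get $\Omega\subseteq B$. As $u$ vanishes quasi-everywhere outside $\Omega$, the set $B\setminus\Omega$ has zero $p$-capacity. Conversely, removing such a set from a ball does not change its frequencies.
\qed

\vskip.3cm
\noindent{\it Proof of Corollary \ref{cor:makai}.} Inequality \eqref{eq:makainew} follows by inserting \eqref{eq:makai}, with exponent $m$, in \eqref{eq:KJnew}. For $m=p$ we have $\beta_p=p$, and we obtain the upper bound on $R_{p,q}(\Omega)$. The lower bound holds because $\Omega$ contains a ball of radius $r_\Omega$.
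\qed

\begin{rem}
Theorem \ref{thm:main} also contains reverse H\"older inequalities of the type proved by Chiti \cite{Ch} for eigenfunctions (see also \cite{AFT}). Indeed, if $u$ is an extremal for $\lambda_{p,m}(\Omega)$, then
\[
\lambda_{p,m}(B)\,\|u^\sharp\|_{L^m}^p\le\int_B|\nabla u^\sharp|^p\,dx\le\int_\Omega|\nabla u|^p\,dx=\lambda_{p,m}(B)\,\|u\|_{L^m}^p\le\lambda_{p,m}(B)\,\|u^\sharp\|_{L^m}^p.
\]
Thus $u^\sharp$ is an extremal for $\lambda_{p,m}(B)$, with the same $L^m$ norm as $u$. By \eqref{eq:main2}, it satisfies $\|u\|_{L^q(\Omega)}\le\|u^\sharp\|_{L^q(B)}$ for every $q\ge m$. This holds in the whole range $1\le m<p^*$.
\end{rem}

\section{Inequalities with critical growth}\label{sec:critical}

\subsection{The Brezis--Nirenberg threshold}
Here it is essential that a single function $u^\sharp$ increases two different norms, one of which is critical.

\vskip.2cm
\noindent{\it Proof of Corollary \ref{cor:BN}.} If $\lambda_{2,2}(\Omega)=0$, then \eqref{eq:BN} is the Sobolev inequality. Otherwise, we apply Theorem \ref{thm:main} with $N=3$ and $p=m=2$. The choices $\Phi(y)=y$ and $\Phi(y)=y^3$ give
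\[
\int_B(u^\sharp)^2\,dx\ge\int_\Omega u^2\,dx\qquad\mbox{and}\qquad\int_B(u^\sharp)^6\,dx\ge\int_\Omega u^6\,dx.
\]
By \eqref{eq:main1} and \eqref{eq:BNball},
\[
\int_\Omega|\nabla u|^2\,dx\ge\int_B|\nabla u^\sharp|^2\,dx\ge\frac{\lambda_{2,2}(B)}4\int_B(u^\sharp)^2\,dx+S\left(\int_B(u^\sharp)^6\,dx\right)^{\frac13}.
\]
Since $\lambda_{2,2}(B)=\lambda_{2,2}(\Omega)$, we obtain \eqref{eq:BN}. The constant $S$ cannot be increased on any open set, because it is the sharp Sobolev constant there. The constant $1/4$ cannot be increased on balls, by \eqref{eq:BNball}.
\qed

\begin{rem}
The extremal for $\lambda_{p,q}$ played a central role in the equality case of Corollary \ref{cor:KJ}. No extremal is available at the threshold $\lambda^*$, and we do not discuss whether balls are the only domains with $\lambda^*=\lambda_{2,2}/4$.
\end{rem}

\subsection{The Moser--Trudinger constant}
In this case we use the first eigenvalue of the $N$-Laplacian as the reference frequency.

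\vskip.2cm
\noindent{\it Proof of Corollary \ref{cor:MT}.} We apply Theorem \ref{thm:main} with $p=m=N$ and
\[
\Phi(y)=\sum_{j\ge N-1}\frac{\alpha_N^j}{j!}\,y^{\frac j{N-1}}.
\]
This function is convex and increasing, since all the exponents are at least $1$. By Fatou's Lemma, the supremum $\mathcal M(B)$ does not change if it is taken over $W^{1,N}_0(B)$. We thus get $\mathcal M(\Omega)\le\mathcal M(B)$. By scaling, $\mathcal M(B_R)=R^N\mathcal M(B_1)$ and $\lambda_{N,N}(B_R)=R^{-N}\lambda_{N,N}(B_1)$. Therefore
\[
\mathcal M(\Omega)\,\lambda_{N,N}(\Omega)\le\mathcal M(B)\,\lambda_{N,N}(B)=\mathcal M(B_1)\,\lambda_{N,N}(B_1),
\]
as claimed.
\qed

\end{document}
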